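\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Scalar curvature of resolutions of klt varieties and of uniruled manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complex projective variety with klt singularities. We construct a resolution $Y\to M$ such that every K\"ahler class of $M$ is a limit of K\"ahler classes of $Y$ along which the best lower bound for the scalar curvature does not drop. If the Mabuchi functional of the class is coercive, the approximating classes contain metrics of constant scalar curvature. As a consequence, a projective manifold is uniruled if and only if some modification of it carries a K\"ahler metric of positive scalar curvature. By an example of Sha and Wang, the modification cannot be omitted. The main new ingredient is that klt singularities can be resolved by a sequence of birational morphisms of Fano type.
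\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}

A basic problem in K\"ahler geometry is to decide which information about scalar curvature survives a birational modification. Brown \cite{Br} treated the blow-up $\sigma$ of a compact K\"ahler manifold $(M,\omega)$ at a point, and Miao--Yang \cite[Theorem 1.1]{MY} the blow-up along a submanifold; see also \cite{SW1}. They found K\"ahler metrics whose scalar curvatures are uniformly close to $\sigma^*S(\omega)$. These theorems do not reach the singular varieties produced by the minimal model program. Here we allow $M$ to have arbitrary klt singularities.

Let $\alpha$ be a K\"ahler class on a projective klt variety $M$, with average scalar curvature $\bar S(\alpha)$. In \eqref{lambda} we define a number $\lambda(M,\alpha)>-\infty$, such that $\lambda-\bar S$ is the coercivity threshold of the Mabuchi functional. If $M$ is smooth, then by Proposition \ref{exist}
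\[
\min\{\lambda(M,\alpha),\bar S(\alpha)\}=\sup_{\omega\in\alpha}\,\min_M S(\omega).
\]
Thus the left side extends the best lower bound for scalar curvature to singular $M$.

We call a birational morphism $\pi:X'\to X$ of projective klt varieties a \emph{Fano step} if there is a klt pair $(X',\Delta')$, with $\Delta'\ge0$ a $\Q$-divisor, such that
\[
K_{X'}+\Delta'=\pi^*(K_X+\Delta),\qquad \Delta=\pi_*\Delta'.
\]
A \emph{Fano tower} is a finite composition of Fano steps. The blow-up of a projective manifold along a submanifold is a Fano step.

\begin{theorem}\label{main}
Let $M$ be a projective klt variety. There is a Fano tower $\sigma:Y\to M$ with $Y$ smooth, and $Y$ can be chosen to dominate any given projective birational model of $M$. For every such $\sigma$ and every K\"ahler class $\alpha$ on $M$, there are K\"ahler classes $\alpha_j\to\sigma^*\alpha$ on $Y$ with
\[
\liminf_{j\to\infty}\lambda(Y,\alpha_j)\ge\lambda(M,\alpha).
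\]
Moreover, the following hold.
\begin{enumerate}[label=(\arabic*)]
\item If $a<\min\{\lambda(M,\alpha),\bar S(\alpha)\}$, then for large $j$ the class $\alpha_j$ contains a K\"ahler metric with $S>a$.
\item If the Mabuchi functional of $\alpha$ is coercive, that is, $\lambda(M,\alpha)>\bar S(\alpha)$, then for large $j$ the class $\alpha_j$ contains a constant scalar curvature K\"ahler (cscK) metric $\omega_j$, and $S(\omega_j)\to\bar S(\alpha)$.
\end{enumerate}
\end{theorem}

Applying Theorem \ref{main} to Mori fibre spaces gives a metric characterization of uniruledness in every dimension.

\begin{theorem}\label{uni}
A projective manifold $M$ is uniruled if and only if there is a birational morphism $Y\to M$ from a projective manifold which admits a K\"ahler metric with $S>0$.
\end{theorem}

No gluing is used. The proof has three parts.

\begin{enumerate}[label=(\Roman*)]
\item We construct the tower (Theorem \ref{tower}). We fix a complete flag of algebraically integrable foliations and make its members log canonical one after another. Each step is a Fano step and strictly raises a threshold. The process stops by the ACC theorem of Cascini--Liu--Spicer--Svaldi \cite{CLSS}; for this use of an ACC theorem compare \cite{Bi}. We then show that a log canonical flag forces quotient singularities.
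\item We show that $\lambda$ does not drop under a Fano step (Proposition \ref{step}). When $X'$ is smooth, this is essentially the openness theorem of Boucksom--Jonsson--Trusiani \cite{BJT}. We follow their strategy, and give a proof because our $X'$ is singular.
\item We show that $\lambda\to\infty$ along the adiabatic classes of any klt Fano fibration (Proposition \ref{fib}).
\end{enumerate}

\subsection{Relations to recent work on positive scalar curvature}

A projective manifold with a K\"ahler metric of positive total scalar curvature is uniruled \cite{HW,BDPP}. Conversely, every uniruled K\"ahler surface has a K\"ahler metric with $S>0$, by Yau \cite{Yau} and Brown \cite{Br}. Yang \cite[Conjecture 4.7]{Yang} conjectured the converse in all dimensions for the total scalar curvature, and Brown \cite[Conjecture 7.4]{Br} conjectured it for $S>0$. Miao--Yang \cite[\S1.3]{MY} suggested an approach through Mori fibre spaces and treated smooth Fano fibrations.

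Sha--Wang \cite{SW2} then disproved both conjectures. In each dimension $n\ge3$ they found a uniruled projective manifold on which every K\"ahler metric has negative total scalar curvature. Theorem \ref{uni} says that, for projective manifolds, the stronger conjecture is true up to birational equivalence. Together with their example it shows that the blow-up theorem of \cite{MY} has no converse (Corollary \ref{down}).

The equivalence between $S>0$ and the coercivity of a shifted Mabuchi functional is due to Sha \cite{Sha}. Proposition \ref{exist} adapts it to other lower bounds. The cscK conclusion of Theorem \ref{main} was known for varieties having a resolution of Fano type, that is, a tower of length one \cite{BJT}. Liu \cite{Liu} has recently treated the existence of singular cscK metrics on the klt variety itself without that hypothesis. See also \cite{SD} for cscK metrics on birational models.

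\subsection{Further discussions}

Two natural statements are not proved here. First, Theorem \ref{main} transfers lower bounds and constancy of the scalar curvature. It does not give uniform approximation of a nonconstant function $S(\omega)$, as \cite{MY} does for smooth blow-ups. Second, the tower is built from rational functions, so we do not obtain Theorem \ref{uni} for nonprojective K\"ahler manifolds. The results that we use from the preprints \cite{CLSS,ACSS} are stated in Theorem \ref{quoted}.

Sections \ref{s2} and \ref{s3} construct the tower. Section \ref{s4} collects the pluripotential theory, and Section \ref{s5} proves the main theorems. Section \ref{s6} gives two consequences. The a priori estimates are in Appendix \ref{app}.

\section{Log models and related thresholds}\label{s2}

\subsection{Notations}

\begin{enumerate}[label=(\Roman*)]
\item A \emph{log model} is a log canonical (lc) pair $(X,\Sigma)$, where $X$ is projective, $\Q$-factorial and klt of dimension $n$, and $\Sigma$ is reduced. For a birational morphism $X'\to X$, we let $\Sigma'$ be the strict transform of $\Sigma$ plus all exceptional prime divisors. Objects attached to $(X',\Sigma')$ carry a prime, and similarly for tildes.

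\item For a foliation $\F$, put $\V_\F=T_\F\cap T_X(-\log\Sigma)$. Then $-c_1(\V_\F)=K_\F+\Sigma^h$, where $\Sigma^h$ is the non-invariant part of $\Sigma$. For a prime divisor $E$ over $X$, let $A_\F(E)$ be the order of pole along $E$ of a local generator of $\det\V_\F$, viewed as a rational section of $\bigwedge^{\operatorname{rk}\F}T(-\log E)$. If $\det\V_\F$ is not Cartier, take a power and divide. This is the usual foliated log discrepancy of $(\F,\Sigma^h)$, and $A:=A_{T_X}$ is the log discrepancy of $(X,\Sigma)$. We extend these functions homogeneously to divisorial valuations $v$. If $X'$ is $\Q$-factorial, then
\begin{equation}\label{change}
A_\F(v)=A'_\F(v)+v\Big(\sum_{E\text{ exceptional}}A_\F(E)\,E\Big).
\end{equation}

\item We say that $\F$ is \emph{lc} on $(X,\Sigma)$ if $A_\F\ge0$. Put
\[
a_s=A+sA_\F,\qquad s(X,\Sigma;\F)=\sup\{s\ge0: a_s\ge0\}.
\]
Thus $\F$ is lc exactly when $s(X,\Sigma;\F)=\infty$.

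\item Consider a finite cover of an open subset of $X$ which is \'etale in codimension one outside $\Sigma$, with the reduced preimage of $\Sigma$ as boundary. The value of $A_\F$ at a valuation of the cover is its value at the restricted valuation, since finite maps identify the sheaves $T(-\log E)$ at generic points of divisors. The definitions also apply to analytic divisors over Euclidean open sets.
\end{enumerate}

\subsection{Results on algebraically integrable foliations}

\begin{theorem}\label{quoted}
Let $\F$ denote an algebraically integrable foliation.
\begin{enumerate}[label=(\alph*)]
\item \cite[Theorem D]{CLSS} Let $X$ range over normal $n$-dimensional varieties, with $K_X$ and $K_\F$ $\Q$-Cartier and with empty boundary. The numbers $\sup\{t\in[0,1]:(1-t)A+tA_\F\ge0\}$ satisfy the ascending chain condition (ACC).
\item \cite{AK}, \cite[Theorem 2.2]{ACSS} Given a log model $(X,\Sigma)$, there is a projective birational morphism $p:\wt X\to X$, with $\wt X$ $\Q$-factorial, and an equidimensional toroidal contraction $f:\wt X\to Z$ inducing $\F$. The base $(Z,\Sigma_Z)$ is log smooth, and $\wt\Sigma$ lies in the toroidal boundary of $\wt X$.
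\item \cite[Theorem 3.9]{ACSS} Let $(\F,\Gamma)$ be an lc foliated pair on a normal projective variety, with $\Gamma\ge0$. Every $(K_\F+\Gamma)$-negative extremal ray is spanned by a curve tangent to $\F$.
\end{enumerate}
\end{theorem}

In (b), the relative logarithmic tangent sheaf of the toroidal boundary is a subbundle of the logarithmic tangent bundle. Hence
\begin{equation}\label{tor}
\wt A\ge0,\qquad \wt A_\F\ge0,\qquad K_\F\sim K_{\wt X}+f^{-1}(\Sigma_Z)_{\rm red}-f^*(K_Z+\Sigma_Z).
\end{equation}
The two inequalities also hold for analytic divisors, because logarithmic forms pull back to logarithmic forms. By \eqref{change}, the condition $a_s\ge0$ can be tested on the exceptional divisors of $p$. In particular $s(X,\Sigma;\F)$ is rational or infinite.

\begin{lemma}\label{acc}
In a fixed dimension, the numbers $s(X,\Sigma;\F)$ contain no infinite strictly increasing sequence.
\end{lemma}

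\begin{proof}
Cover $X$ by finitely many affine sets $U$, each with a finite cover, \'etale in codimension one, on which $\Sigma$ is cut out by one function $g$. The threshold of $X$ is the minimum of those of the sets $U$. Let $U_m$ be a component of the normalization of $\{y^m=g\}$, with empty boundary. Its discrepancy functions are
\[
A(v)+v(\Sigma)/m\qquad\text{and}\qquad A_\F(v)+v(\Sigma^h)/m .
\]
They decrease to $A$ and $A_\F$, so the thresholds of $U_m$ decrease to that of $U$. Therefore $s/(1+s)$ lies in the closure of the set in Theorem \ref{quoted}(a). The closure of an ACC set satisfies the ACC.
\end{proof}

\subsection{Raising the threshold}

Assume that $s=s(X,\Sigma;\F)$ is finite, and fix $p:\wt X\to X$ as in Theorem \ref{quoted}(b). Let $\mathcal S$ be the set of $p$-exceptional prime divisors $E$ with $a_s(E)=0$.

\begin{lemma}\label{extract}
For each $\delta\in(0,1)$ there is a klt pair $(X,\Delta)$ with $\Delta\ge(1-\delta)\Sigma$, such that every $E\in\mathcal S$ has log discrepancy at most $\delta$.
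\end{lemma}

\begin{proof}
Take rational numbers $0<\epsilon\ll\kappa\ll\delta$. On $\wt X$ put
\[
N=K_\F+(1-\epsilon)\wt\Sigma^h,\qquad \Theta=f^{-1}(\Sigma_Z)_{\rm red}+(1-\epsilon)\wt\Sigma^h .
\]
By \eqref{tor}, $N\sim_{\Q,Z}K_{\wt X}+\Theta$. The pair $(\wt X,\Theta)$ is lc, and it becomes klt after subtracting a small multiple of $f^*\Sigma_Z$. By \cite{BCHM}, it has a $\Q$-factorial minimal model $W$ over $X\times Z$. Let $q:W\to X$ be the induced morphism.

The variety $W$ is klt and $(W,\Theta_W)$ is lc. The foliated pair $(\F,(1-\epsilon)\wt\Sigma^h_W)$ is lc too, because $\wt X\dashrightarrow W$ is $N$-negative. We claim that $N_W$ is $q$-nef. Otherwise Theorem \ref{quoted}(c) gives an $N_W$-negative curve which is contracted by $q$ and tangent to $\F$. Such a curve is also contracted by $W\to Z$, and this contradicts nefness over $X\times Z$.

Let $c=(1-\kappa)s$. Define $B$ by $p_*B=(1-\kappa)\Sigma$ and
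\[
K_{\wt X}+B+cN=p^*\big(K_X+(1-\kappa)\Sigma+c\,p_*N\big).
\]
Let $A_X>0$ be the log discrepancy of $(X,0)$. The divisor $B$ is supported on $\wt\Sigma$, and its coefficient along a component $E$ is
\[
1-(1-\kappa)a_s(E)-\kappa A_X(E)+O(\epsilon).
\]
Hence $B\le(1-\epsilon)\Theta$, and $(W,B_W)$ is sub-klt. Since $N_W$ is $q$-nef and $q$-big, there is an effective $\Gamma\sim_{\Q,X}cN_W$ with $(W,B_W+\Gamma)$ sub-klt. Then $K_W+B_W+\Gamma=q^*(K_X+\Delta)$, where $\Delta=(1-\kappa)\Sigma+q_*\Gamma$. So $(X,\Delta)$ is klt.

On a common resolution, $K_{\wt X}+B+cN$ and $K_W+B_W+cN_W$ have the same pullback, while the pullback of $N$ is at least that of $N_W$. So for $E\in\mathcal S$,
\[
A_{X,\Delta}(E)\le A_{W,B_W}(E)\le A_{\wt X,B}(E)=\kappa A_X(E)+O(\epsilon)\le\delta. \qedhere
\]
\end{proof}

\begin{proposition}\label{raise}
There is a Fano step $\pi:X'\to X$ such that $(X',\Sigma')$ is a log model and $s(X',\Sigma';\F)>s$. It has the following further property. Let $\hat U$ be a finite cover of an open subset of $X$, \'etale in codimension one, and let $\xi$ be a section of $\V_\F$ on $\hat U$. Then $\xi$ is a regular section of $T(-\log\hat E)$ at the generic point of every divisor $\hat E$ lying over a $\pi$-exceptional divisor.
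\end{proposition}

\begin{proof}
Choose a rational $s'>s$ such that $a_{s'}(E)>0$ for all $p$-exceptional $E\notin\mathcal S$. Let $D=\sum a_{s'}(E)E$, summed over the $p$-exceptional divisors. For divisible $m$, consider the ideal sheaves
\[
\mathfrak a_m=p_*\OO(mD)=\{g\in\OO_X:\ \ord_Eg\ge-m\,a_{s'}(E)\text{ for all }E\in\mathcal S\}.
\]
By \eqref{change} and \eqref{tor}, $a_{s'}(v)\ge v(D)$. Hence
\begin{equation}\label{ideal}
v(\mathfrak a_m)+m\,a_{s'}(v)\ge0
\end{equation}
for all divisorial $v$, including analytic ones.

By Lemma \ref{extract} and \cite[Corollary 1.4.3]{BCHM}, there is a $\Q$-factorial model $X''\to X$ which extracts exactly $\mathcal S$. It carries a klt boundary that is crepant over $X$. By \cite{BCHM}, the strict transform of $D$ therefore has an ample model $X^c$ over $X$, which is a birational contraction of $X''$. For divisible $m$, $X^c$ is the normalized blow-up of $\mathfrak a_m$, its exceptional divisors lie in $\mathcal S$, and
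\begin{equation}\label{rees}
\mathfrak a_m\OO_{X^c}=\OO\Big(m\sum_{E\subset X^c}a_{s'}(E)E\Big).
\end{equation}
The crepant pullback to $X^c$ of the pair in Lemma \ref{extract} is klt with effective boundary. So $X^c$ has a small $\Q$-factorialization $X'$. The crepant boundary on $X'$ is at least $(1-\delta)\Sigma'$. Thus $\pi$ is a Fano step, and letting $\delta\to0$ shows that $(X',\Sigma')$ is lc. By \eqref{change}, \eqref{rees} and \eqref{ideal},
\[
a'_{s'}(v)=a_{s'}(v)+v(\mathfrak a_m)/m\ge0 .
\]
Hence $s(X',\Sigma';\F)\ge s'>s$.

Let $\mathfrak b$ be the integral closure of $\mathfrak a_m\OO_{\hat U}$. A holomorphic germ $g$ lies in $\mathfrak b$ if and only if $v(g)+m\,a_{s'}(v)\ge0$ for all analytic divisorial $v$ over a small neighbourhood. Necessity is \eqref{ideal}. Sufficiency holds because, by \eqref{rees}, equality holds in \eqref{ideal} at the Rees valuations of $\mathfrak b$.

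This description depends only on $\Sigma$ and $\F$. The local flow of $\xi$ preserves both, so it preserves $\mathfrak b$. The flow therefore lifts to the normalized blow-up of $\mathfrak b$ and preserves its exceptional divisors. These include the divisors $\hat E$.
\end{proof}

\section{Resolution by a Fano tower}\label{s3}

\begin{theorem}\label{tower}
Every projective klt variety $M$ admits a Fano tower $Y\to M$ with $Y$ smooth.
\end{theorem}

Fix a transcendence basis $t_1,\dots,t_n$ of $\mathbb C(M)$. Let $\F_r$ be the foliation of rank $r$ defined by $dt_{r+1}=\dots=dt_n=0$, and write $\V_r=\V_{\F_r}$. Thus $\V_1\subset\dots\subset\V_n=T_X(-\log\Sigma)$. We work with log models such that
\begin{equation}\label{star}
(t_1,\dots,t_n):X\setminus\Sigma\longrightarrow(\mathbb C^*)^n\quad\text{is an \'etale morphism.}
\end{equation}
Since $X$ is $\Q$-factorial, the exceptional locus of a birational morphism $X'\to X$ is a divisor. So \eqref{star} passes to $(X',\Sigma')$.

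A \emph{chart} is a finite abelian Galois cover $\hat U$ of an affine open subset of $X$, \'etale in codimension one, on which all $\det\V_r$ are trivial and the pullback of each component of $\Sigma$ is principal. Index one covers provide a chart over a neighbourhood of each point. Charts are klt, hence Cohen--Macaulay.

\subsection{Log canonical flags}

\begin{lemma}\label{codim2}
Assume \eqref{star}, and assume that $\F_r$ is lc. Let $V\to X$ be quasi-finite and \'etale in codimension one, with $V$ smooth. Then on $V$ the sheaf $\V_r$ is a subbundle of $T_V(-\log\Sigma)$ outside a subset of codimension three.
\end{lemma}

\begin{proof}
The sheaf $\V_r$ is saturated and reflexive. So it is a subbundle in codimension one and locally free in codimension two. Suppose that the locus where it is not a subbundle has a component $Z$ of codimension two. By \eqref{star}, $Z\subset\Sigma$. The flows of sections of $\V_r$ preserve this locus, so
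\begin{equation}\label{tangent}
\text{every local section of $\V_r$ is tangent to $Z$.}
\end{equation}

Since the pair is lc, near a general point $z\in Z$ there are coordinates $x,y,z_k$ with $Z=\{x=y=0\}$, and with $\Sigma=\{x=0\}$ or $\Sigma=\{xy=0\}$. Choose a basis
\[
\xi_i=a_i\,x\partial_x+b_i\,\partial_y+\textstyle\sum_kc_{ik}\partial_{z_k}\qquad(1\le i\le r)
\]
of $\V_r$ such that $\xi_1$ vanishes along $Z$ as a section of $T_V(-\log\Sigma)$.

Let $v$ be the monomial valuation with $v(x)=3$ and $v(y)=2$. The logarithmic order of $\xi_i$ along $v$ is $\min\{v(a_i),v(b_i)-2,v(c_{ik})\}$. It is nonnegative, because $b_i\in(x,y)$ by \eqref{tangent}. As $A_{\F_r}(v)\ge0$, the order of $\xi_1$ must be zero. Since $a_1,c_{1k}\in(x,y)$, we get $v(b_1)=2$. This excludes $\Sigma=\{xy=0\}$, for then $b_1\in y\cdot(x,y)$.

So $\Sigma=\{x=0\}$ and $\gamma:=\partial_yb_1(z)\ne0$. The linear part of $\xi_1$, acting on $\mathfrak m_z/\mathfrak m_z^2$, kills $x$, has image in the span of $x,y$, and has eigenvalues $\gamma,0,\dots,0$. Consider the Jordan decomposition of $\xi_1$ on $\widehat\OO_z$. Its semisimple part is $\gamma u\partial_u$ in suitable formal coordinates. It kills every function killed by $\xi_1$, and preserves every ideal preserved by $\xi_1$.

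By \eqref{star}, each $t_i$ is a unit times a power of $x$, so $t_i$ or $1/t_i$ is regular at $z$. Hence $\partial_ut_i=0$ for $i>r$. Also $u\partial_ux\in(x)$. We have $u\notin(x)$, since $u$ and $x$ have different eigenvalues, so $\partial_ux\in(x)$. Thus $\partial_u$ lies in the completion of $\V_r$.

The linear part of $u$ lies in the span of $x,y$, so $du$ vanishes on $T_zZ$. But $du(\partial_u)=1$. This contradicts \eqref{tangent}.
\end{proof}

\begin{lemma}\label{free}
Assume \eqref{star}, and assume that $\F_1,\dots,\F_r$ are lc. Then $\V_1,\dots,\V_r$ are free on every chart $\hat U$.
\end{lemma}

\begin{proof}
We argue by induction on $j\le r$, starting from $\V_0=0$. On a chart the reflexive hull of $\V_j/\V_{j-1}$ is trivial. This gives a complex
\[
0\longrightarrow\V_{j-1}\longrightarrow\V_j\longrightarrow\OO\longrightarrow0 .
\]
Outside codimension three, $\hat U$ is \'etale locally a quotient $V/G$, with $V$ smooth and $G$ finite and acting freely in codimension one \cite[\S9]{GKKP}. By Lemma \ref{codim2}, the corresponding complex on $V$ is exact outside codimension three. Taking $G$-invariants, we see that our complex is exact outside a closed set $Z\subset\hat U$ of codimension at least three.

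Since $\hat U$ is affine and Cohen--Macaulay, $H^1(\hat U\setminus Z,\OO)=0$. As $\V_{j-1}$ is free, the sequence splits on $\hat U\setminus Z$. The reflexive sheaf $\V_j$ is therefore free.
\end{proof}

\subsection{Construction of the tower}

We use $\Q$-factorial dlt modifications of lc pairs $(X,\Gamma)$, with $X$ $\Q$-factorial and klt \cite[Theorem 3.1]{KK}. They are Fano steps: take $\Delta=(1-\kappa)\Gamma$ with $\kappa>0$ small.

\begin{proof}[Proof of Theorem \ref{tower}]
\textbf{Step 1.} \emph{A log model satisfying \eqref{star}.}
A small $\Q$-factorialization $X\to M$ is a Fano step. Choose a reduced divisor $D$ outside which $(t_1,\dots,t_n)$ is an \'etale morphism to $(\mathbb C^*)^n$, and start with $\Sigma=0$.

Let $c>0$ be the lc threshold of $D$ with respect to $(X,\Sigma)$. If $c<1$, take a dlt modification of $(X,\Sigma+cD)$, and let $D'$ be the strict transform of $D$. The pair $(X',\Sigma'+cD')$ is dlt, so $D'$ contains none of its lc centres. Hence the threshold strictly increases. By the ACC for lc thresholds \cite[Theorem 1.1]{HMX}, we reach $c=1$ after finitely many steps. We then replace $\Sigma$ by $\Sigma+D$.

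\smallskip
\textbf{Step 2.} \emph{Making the flag lc.}
Suppose that $\F_1,\dots,\F_{r-1}$ are lc and $\F_r$ is not. Apply Proposition \ref{raise} to $\F_r$. Let $E$ be an exceptional divisor of this step and let $j<r$.

By Lemma \ref{free}, on a chart $\det\V_j$ is generated by a product $\xi_1\wedge\dots\wedge\xi_j$ of sections of $\V_j\subset\V_r$. Each $\xi_i$ is logarithmic along the divisors over $E$, so $A_{\F_j}(E)\le0$. Since $\F_j$ is lc, $A_{\F_j}(E)=0$. By \eqref{change}, $\F_j$ is still lc on $(X',\Sigma')$.

We may therefore repeat the step. By Lemma \ref{acc}, $\F_r$ becomes lc after finitely many repetitions. By induction on $r$, we reach a log model on which the whole flag is lc.

\smallskip
\textbf{Step 3.} \emph{Quotient singularities.}
Take a dlt modification of $(X,\Sigma)$. Its exceptional divisors satisfy $A(E)=0$. On a chart, let $\beta_j$ generate the determinant of the annihilator of $\V_j$ in $\Omega^{[1]}(\log\Sigma)$. The logarithmic order of $\beta_j$ along a valuation is $A-A_{\F_j}$. Reflexive logarithmic forms on an lc pair extend with logarithmic poles to log resolutions \cite[Theorem 1.5]{GKKP}, so this order is nonnegative. Hence $A_{\F_j}(E)=0$, and the flag stays lc. We may thus assume that $(X,\Sigma)$ is dlt.

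By Lemma \ref{free}, $\Omega^{[1]}(\log\Sigma)$ is free on each chart $\hat U$. Fix a point of $\hat U$, and let $y_1,\dots,y_k$ define the pullbacks of the components of $\Sigma$ that pass through it. Each pair $(\hat U,\{y_i=0\})$ is plt, so $\{y_i=0\}$ is a normal Cartier divisor. In particular $\hat U$ is smooth, and $\Sigma$ has normal crossings, at the codimension one points of this divisor. Residues along it are therefore regular functions.

The residue of $d\log y_l$ along $\{y_i=0\}$ is $\delta_{il}$. So the forms $d\log y_i$ can be completed to a local basis by forms $\eta_1,\dots,\eta_{n-k}$ with zero residues. Then the $dy_i$ and the $\eta_l$ form a basis of $\Omega^{[1]}_{\hat U}$. A klt variety with locally free tangent sheaf is smooth \cite[Theorem 6.1]{GKKP}. Hence all charts are smooth.

\smallskip
\textbf{Step 4.} \emph{Removing the quotient singularities.}
Now $X$ is the coarse space of a smooth Deligne--Mumford stack with abelian stabilizers and trivial generic stabilizer. By Bergh \cite[Theorem 1.2]{Be}, a finite sequence of blow-ups along smooth centres and root constructions along smooth divisors gives a smooth stack with smooth coarse space.

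Root constructions do not change the coarse space. A blow-up induces a projective birational morphism $X'\to X$ of coarse spaces. The orbifold pair $(X',\Delta_0)$ is klt, and $-(K_{X'}+\Delta_0)$ is semiample over $X$. Adding to $\Delta_0$ a general effective $\Q$-divisor in that relative class shows that $X'\to X$ is a Fano step.
\end{proof}

\section{Analysis in spaces of finite energy}\label{s4}

We write $dd^c=\sqrt{-1}\partial\bar\partial$ and $S(\omega)=\tr_\omega\Ric(\omega)$. The symbol $[D]$ denotes $2\pi$ times the current of integration along $D$.

Let $\omega$ be a K\"ahler form on a projective klt variety $X$. Let $\mu$ be the measure given by a smooth Hermitian metric on $-K_X$, and let $\rho$ be the curvature form of that metric. We pull everything back to a resolution $W$. There $\mu$ has an $L^p$ density for some $p>1$, and $\omega^n\le C\mu$. We refer to \cite{BBEGZ} for this setting.

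For a bounded $\omega$-psh function $\phi$ put $\omega_\phi=\omega+dd^c\phi$. For a difference $T$ of closed positive $(1,1)$-currents and a measure $\nu$, put
\begin{gather*}
\bE(\phi)=\frac1{n+1}\sum_{i=0}^n\int\phi\,\omega_\phi^i\wedge\omega^{n-i},\qquad
\bE_T(\phi)=\sum_{i=0}^{n-1}\int\phi\,T\wedge\omega_\phi^i\wedge\omega^{n-1-i},\\
\bH_\nu(\phi)=\int\log\frac{\omega_\phi^n}{\nu}\;\omega_\phi^n,\qquad \bK=\bH_\mu-\bE_\rho .
\end{gather*}
The average scalar curvature is $\bar S=n\int\rho\wedge\omega^{n-1}/\int\omega^n$, and the Mabuchi functional is $\bK+\bar S\,\bE$. If $X$ is smooth, the differential of $\bK$ is $-S(\omega_\phi)\omega_\phi^n$. We define
\begin{equation}\label{lambda}
\lambda(X,[\omega])=\sup\big\{a:\ \bK+a\bE\text{ is bounded below on }\{\sup\phi=0\}\big\}.
\end{equation}
This does not depend on $\mu$ or on the representative $\omega$.

The functionals $\bE$ and $\bE_T$, for $T\ge0$, are increasing. They are continuous along uniformly bounded decreasing sequences. We also have
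\begin{equation}\label{basic}
\bE(w)-\bE(\phi)\le\int(w-\phi)\,\omega_\phi^n,\qquad \bE_\omega(\phi)=(n+1)\bE(\phi)-\int\phi\,\omega_\phi^n .
\end{equation}
Consequently
\begin{equation}\label{dom}
|\bE_\theta(\phi)|\le L(n+1)|\bE(\phi)|\qquad\text{if }\phi\le0\text{ and }-L\omega\le\theta\le L\omega.
\end{equation}
In particular $\bK\ge C\bE-C$ for $\phi\le0$, so $\lambda>-\infty$. For smooth $\theta$ as in \eqref{dom}, $\bE_\theta$ extends to the finite energy class $\mathcal E^1(\omega)$ by decreasing limits, and hence so does $\bK$.

If $G\subset W$ is exceptional over $X$, then $\bE_{[G]}=0$, because $G\cdot[\omega]^{n-1}=0$. If $\chi$ is a difference of quasi-psh functions, integration by parts gives
\begin{equation}\label{parts}
\bE_{dd^c\chi}(\phi)=\int\chi\,(\omega_\phi^n-\omega^n).
\end{equation}
For $\nu=e^{-\chi}\mu$ let $\Ric(\nu)=-dd^c\log\nu$, as a current on $W$. The last two facts give
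\begin{equation}\label{measure}
\bK=\bH_\nu-\bE_{\Ric(\nu)}-\int\chi\,\omega^n .
\end{equation}

\begin{lemma}\label{cut}
If $\lambda(X,[\omega])<a$, then for every $R>0$ there is a bounded $\omega$-psh function $\psi$ with
\[
\sup\psi=0,\qquad \bE(\psi)=-R,\qquad \bK(\psi)\le\bK(0)+aR .
\]
\end{lemma}

\begin{proof}
Since $\bK+a\bE$ is unbounded below and $\bK\ge C\bE-C$, there is $\phi$ with $\sup\phi=0$, $\bE(\phi)\le-R$ and $(\bK+a\bE)(\phi)\le\bK(0)$. The weak geodesic $\phi_t$ from $0$ to $\phi$ satisfies $\phi\le\phi_t\le0$, so $\sup\phi_t=0$. The energy $\bE$ is affine along it.

Apply \eqref{measure} with $\nu$ a smooth volume form. It shows that $\bK+\bar S\bE$ is, up to a constant, the Mabuchi functional of the big and nef class $[\omega]$ on $W$. That functional is convex along geodesics between potentials with minimal singularities, by Di Nezza--Lu \cite{DL}, who extend \cite{BB}. Take $\psi=\phi_t$ with $\bE(\phi_t)=-R$.
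\end{proof}

The next two lemmas are versions of the compactness results in \cite{BBEGZ,BJT}. In both, $\nu$ is a measure on $W$ with $L^p$ density for some $p>1$. We use Young's inequality $xy\le y\log y+e^x$ for $x,y\ge0$.

\begin{lemma}\label{int}
Let $\psi_j\le0$ be psh with respect to a fixed K\"ahler form on $W$. Assume that $\psi_j\to u$ in $L^1$ and that $u$ has zero Lelong numbers. Let $f_j\ge0$ satisfy $\int f_j\log f_j\,d\nu\le C$ and $f_j\to f$ weakly in $L^1(\nu)$. Then $\int\psi_jf_j\,d\nu\to\int uf\,d\nu$.
\end{lemma}

\begin{proof}
By Demailly--Koll\'ar \cite{DK}, $e^{-k\psi_j}\to e^{-ku}$ in $L^1$ for every $k>0$. By H\"older's inequality and Vitali's theorem, $\int e^{k|\psi_j-u|}d\nu\to\nu(W)$. Young's inequality gives
\[
\limsup_j\int|\psi_j-u|f_j\,d\nu\le\frac{C+\nu(W)}k\qquad\text{for every }k .
\]
In the same way, $\int|u-\max(u,-l)|f_j\,d\nu\to0$ as $l\to\infty$, uniformly in $j$. Weak convergence applies to the bounded function $\max(u,-l)$.
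\end{proof}

\begin{lemma}\label{compact}
Let $\eta\ge0$ be a smooth closed $(1,1)$-form on $W$, and let $\omega_j=\omega+\epsilon_j\eta$ with $\epsilon_j\searrow0$. Denote the functionals of $\omega_j$ by a superscript $j$. Let $\psi_j$ be bounded and $\omega_j$-psh, with $\sup\psi_j=0$ and $\bH^j_\nu(\psi_j)\le C$. Then a subsequence converges in $L^1$ to some $u\in\mathcal E^1(\omega)$ with $\sup u=0$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item The Monge--Amp\`ere measures of $\psi_j$ converge to $\omega_u^n$, and $\bH_\nu(u)\le\liminf\bH_\nu^j(\psi_j)$.
\item $\bE^j(\psi_j)\to\bE(u)$ and $\bE^j_{\omega_j}(\psi_j)\to\bE_\omega(u)$.
\item $\limsup\bE^j_T(\psi_j)\le\bE_T(u_k)$ for every closed positive current $T$ and every $k$, where $u_k=\max(u,-k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $(\omega_j+dd^c\psi_j)^n=f_j\nu$. After passing to a subsequence, $\psi_j\to u$ in $L^1$ and $f_j\to f$ weakly in $L^1(\nu)$. The uniform Skoda estimate gives $\int e^{-c\psi_j}d\nu\le C$ for some $c>0$. So \eqref{basic} and Young's inequality give $-\bE^j(\psi_j)\le\int(-\psi_j)f_j\,d\nu\le C$.

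The functions $\max\{(\sup_{l\ge j}\psi_l)^*,-k\}$ are $\omega_j$-psh, lie above $\psi_j$, and decrease to $u_k$. This proves (iii), and likewise $\limsup\bE^j(\psi_j)\le\bE(u_k)$. Hence $u\in\mathcal E^1(\omega)$, and $u$ has zero Lelong numbers on $W$ \cite[Theorem 1.1]{BBEGZ}.

For bounded $\omega$-psh $w$, \eqref{basic} gives $\bE^j(\psi_j)-\int\psi_jf_j\,d\nu\ge\bE^j(w)-\int wf_j\,d\nu$. By Lemma \ref{int},
\[
\liminf\bE^j(\psi_j)-\int uf\,d\nu\ge\bE(w)-\int wf\,d\nu .
\]
Taking $w=u_k$ and letting $k\to\infty$, we get $\bE^j(\psi_j)\to\bE(u)$. Thus $u$ maximizes $\bE(w)-\int wf\,d\nu$, and $\omega_u^n=f\nu$ by \cite[Theorem 4.1]{BBGZ}. Lower semicontinuity of entropy completes (i). The rest of (ii) follows from \eqref{basic} and Lemma \ref{int}.
\end{proof}

\begin{lemma}\label{extend}
If $\bK+b\bE\ge-C_0$ for all bounded potentials with supremum zero, then the same holds for all $u\in\mathcal E^1(\omega)$ with $\sup u=0$.
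\end{lemma}

\begin{proof}
We may assume that $\omega_u^n=g\mu$ has finite entropy. By \cite{EGZ}, there are bounded $w_k$ with $\sup w_k=0$ and $\omega_{w_k}^n=c_k\min(g,k)\mu$, where $c_k\to1$. Then $\bH_\mu(w_k)\to\bH_\mu(u)$. Apply Lemma \ref{compact} with $\eta=0$. The limit is $u$, by uniqueness of finite energy solutions. Write $\bK=\bH_\mu+\bE_{L\omega-\rho}-L\bE_\omega$ with $L\omega\ge\rho$. Then (ii) and (iii) give $\limsup(\bK+b\bE)(w_k)\le(\bK+b\bE)(u)$.
\end{proof}

\section{Estimates on the threshold}\label{s5}

\subsection{The case of a Fano step}

\begin{proposition}\label{step}
Let $\pi:X'\to X$ be a Fano step. Let $\omega$ and $\eta$ be K\"ahler forms on $X$ and $X'$. Then
\[
\liminf_{\epsilon\to0^+}\lambda\big(X',[\pi^*\omega+\epsilon\eta]\big)\ge\lambda(X,[\omega]).
\]
\end{proposition}

\begin{proof}
Otherwise there are $a<b<\lambda(X,[\omega])$ and $\epsilon_j\searrow0$ such that $\lambda(X',[\omega_j])<a$, where $\omega_j=\pi^*\omega+\epsilon_j\eta$. We work on a resolution $W$ of $X'$. Fix $R>0$. The constants $C_i$ below do not depend on $j$ or $R$. Since $\bK^j(0)\le C_1$, Lemma \ref{cut} gives $\psi_j$ with
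\[
\sup\psi_j=0,\qquad\bE^j(\psi_j)=-R,\qquad\bK^j(\psi_j)\le aR+C_1 .
\]

Let $\Delta$ and $\Delta'$ be as in the definition of a Fano step. Let $\chi=\log|s_\Delta|^2$ for a smooth metric on the $\Q$-line bundle $\OO_X(\Delta)$, and let $\nu=e^{-\chi}\mu$. This measure has $L^p$ density because $(X,\Delta)$ is klt. We have $\Ric(\nu)=\theta+[B]$. Here $\theta$ is a smooth form pulled back from $X$, and $K_W+B$ is the pullback of $K_X+\Delta$.

Let $\wt\Delta\subset W$ be the strict transform of $\Delta$. Since $\Delta'\ge0$, every negative component of $B-\wt\Delta$ is exceptional over $X'$. Choose $L$ with $\theta+L\omega\ge0$, and put $T=\theta+L\omega+[\wt\Delta]\ge0$. Using \eqref{measure} on $X'$, together with $\psi_j\le0$ and $\omega\le\omega_j$, we obtain
\begin{equation}\label{lower}
\bK^j(\psi_j)\ge\bH^j_\nu(\psi_j)-\bE^j_T(\psi_j)+L\,\bE^j_{\omega_j}(\psi_j)-C_2 .
\end{equation}
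The term $-\bE^j_T(\psi_j)$ is nonnegative, and $\bE^j_{\omega_j}(\psi_j)\ge-(n+1)R$. So the entropies are bounded in $j$. Lemma \ref{compact} gives $u\in\mathcal E^1(\omega)$ with $\sup u=0$ and $\bE(u)=-R$, such that for every $k$
\[
aR+C_1+C_2\ge\bH_\nu(u)-\bE_T(u_k)+L\,\bE_\omega(u).
\]

The currents $T$ and $\rho+L\omega+dd^c\chi$ differ by a divisor which is exceptional over $X$. So by \eqref{parts},
\[
\bE_T(u_k)=\bE_{\rho+L\omega}(u_k)+\int\chi\,(\omega_{u_k}^n-\omega^n).
\]
The function $\chi$ is upper semicontinuous, so $\limsup_k\int\chi\,\omega_{u_k}^n\le\int\chi\,\omega_u^n$. The last integral is finite by Young's inequality, and $\bH_\nu(u)-\int\chi\,\omega_u^n=\bH_\mu(u)$. Letting $k\to\infty$, we find $\bK(u)\le aR+C_3$.

On the other hand, $b<\lambda(X,[\omega])$ and Lemma \ref{extend} give $\bK(u)\ge bR-C_4$. For large $R$ this is a contradiction.
\end{proof}

\subsection{The case of a Fano fibration}

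\begin{proposition}\label{fib}
Let $f:X\to Z$ be a surjective morphism of projective varieties. Assume that $X$ is klt, that $-K_X$ is $f$-ample, and that $m=\dim Z<n=\dim X$. Then $X$ has K\"ahler classes for which both $\bar S$ and $\lambda$ are arbitrarily large.
\end{proposition}

\begin{proof}
Choose $H$ very ample on $Z$ such that $-K_X+f^*H$ is ample. We can then choose $\mu$ with $\rho=\eta-\beta$, where $\eta$ is K\"ahler and $\beta$ is the pullback of a K\"ahler form on $Z$. Put $\omega_t=\beta+t\eta$ and $V_t=\int\omega_t^n$ for $0<t\le1$. Since $\beta^{m+1}=0$, the volume $V_t$ is comparable to $t^{n-m}$, and
\begin{equation}\label{adiab}
\omega_t^n\le CV_t\,\mu,\qquad \eta\wedge\omega_t^{n-1}\ge\frac{cV_t}{t}\,\beta^m\wedge\eta^{n-m}.
\end{equation}
As $\beta\le\omega_t$, it follows that $\bar S([\omega_t])\to\infty$ as $t\to0$.

Suppose that $\lambda(X,[\omega_t])<a$ along a sequence $t\to0$. By Lemma \ref{cut}, there are $\psi_t$ with $\sup\psi_t=0$, $\bE(\psi_t)=-V_t$ and $\bK(\psi_t)\le\bK(0)+aV_t$. Here the functionals are those of $\omega_t$. Write $(\omega_t+dd^c\psi_t)^n=V_tf_t\,\mu$. By \eqref{dom}, $|\bE_\beta(\psi_t)|\le(n+1)V_t$. Dividing by $V_t$ and using the first part of \eqref{adiab}, we get
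\[
\int f_t\log f_t\,d\mu-V_t^{-1}\bE_\eta(\psi_t)\le C .
\]
Both terms on the left are bounded below, so both are bounded. By the second part of \eqref{adiab},
\[
\int(-\psi_t)\,\beta^m\wedge\eta^{n-m}\le Ct .
\]
The form $\beta^m\wedge\eta^{n-m}$ is positive on a Zariski open set. By compactness, $\psi_t\to0$ in $L^1$. Lemma \ref{int} now gives $\int\psi_tf_t\,d\mu\to0$ along a subsequence. But \eqref{basic} gives $1=-V_t^{-1}\bE(\psi_t)\le\int(-\psi_t)f_t\,d\mu$, a contradiction.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
The tower exists by Theorem \ref{tower}. By Hironaka's theorem, further blow-ups along submanifolds make it dominate any given model, and these are Fano steps.

Apply Proposition \ref{step} to the steps in turn. For each $a<\lambda(M,\alpha)$, we obtain K\"ahler classes on $Y$ which are arbitrarily close to $\sigma^*\alpha$ and have $\lambda>a$. This gives the sequence $\alpha_j$. Since $K_Y-\sigma^*K_M$ is exceptional, $\bar S(\alpha_j)\to\bar S(\alpha)$.

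Now (1) follows from Proposition \ref{exist}. In case (2), $\lambda(Y,\alpha_j)>\bar S(\alpha_j)$ for large $j$. So the Mabuchi functional of $\alpha_j$ is coercive, and $\alpha_j$ contains a cscK metric by Chen--Cheng \cite{CC2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uni}]
If $Y$ has a K\"ahler metric with $S>0$, then $K_Y$ is not pseudoeffective. So $Y$ and $M$ are uniruled \cite{BDPP}.

Conversely, let $M$ be uniruled. Then $K_M$ is not pseudoeffective, and by \cite[Corollary 1.3.3]{BCHM} $M$ is birational to a klt Mori fibre space $X\to Z$. Proposition \ref{fib} gives a K\"ahler class on $X$ with $\bar S>0$ and $\lambda>0$. Apply Theorem \ref{main}(1) to $X$ with $a=0$, choosing $Y$ to dominate $M$.
\end{proof}

\section{Further remarks}\label{s6}

Propositions \ref{fib} and \ref{exist} show that a projective manifold with a Fano fibration has a K\"ahler metric with $S>0$, even if the fibration has singular fibres. In the projective case, this removes the submersion hypothesis from the corresponding proposition of \cite{MY}.

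The blow-down question in \cite[\S1.3]{MY} is posed for balanced metrics. Its K\"ahler analogue has a negative answer, even when the blow-down is projective.

\begin{corollary}\label{down}
For every $n\ge3$ there are a projective $n$-dimensional manifold $M$ and a submanifold $X\subset M$, such that $Bl_XM$ admits a K\"ahler metric with $S>0$ and $M$ does not.
\end{corollary}

\begin{proof}
Let $M_0$ be the uniruled manifold of \cite{SW2}, and let $Y\to M_0$ be given by Theorem \ref{uni}. Weak factorization \cite{AKMW} joins $Y$ to $M_0$ by blow-ups and blow-downs of projective manifolds along submanifolds. At some step the existence of a K\"ahler metric with $S>0$ is lost. By \cite{MY}, or by Theorem \ref{main}, that step is a blow-down.
\end{proof}

\appendix

\section{Metrics with a given lower scalar curvature bound}\label{app}

For the lower bound zero, the following result is due to Sha \cite[Theorem A]{Sha}. We use his equation with a shift. The $C^0$ estimate follows \cite{CC1,DD}, with an envelope argument in the style of \cite{GL}.

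\begin{proposition}\label{exist}
If $Y$ is smooth, then $\min\{\lambda(Y,\alpha),\bar S(\alpha)\}=\sup_{\omega\in\alpha}\min_YS(\omega)$.
\end{proposition}

\begin{proof}
Fix $\omega\in\alpha$ and take $\mu=\omega^n$. For a smooth function $h>0$, the equation
\begin{equation}\label{eq}
(S(\omega_\phi)-t)\,\omega_\phi^n=h\,\omega^n
\end{equation}
is the critical point equation of $\mathbf G=\bK+t\bE+\int\phi\,h\,\omega^n$. This functional is convex along weak geodesics. By the slope inequality \cite[Lemma 3.5]{BB}, a solution minimizes it among smooth potentials.

If $S(\omega)>t$, then $\phi=0$ solves \eqref{eq} with $h=S(\omega)-t$. So $\bK+t\bE\ge\bK(0)$ for smooth $\phi\le0$. Potentials of finite entropy can be approximated by smooth ones with convergent energy and entropy \cite{BDL}. Hence $\lambda\ge t$, and clearly $\bar S>t$.

Conversely, let $a<\min\{\lambda,\bar S\}$. Choose $a_0<\min\{a,\min S(\omega)\}$, and consider \eqref{eq} with
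\[
h=\frac{\bar S-t}{\bar S-a_0}\,(S(\omega)-a_0),\qquad a_0\le t\le a .
\]
At $t=a_0$, the function $\phi=0$ is a solution. At any solution, the Hessian of $\mathbf G$ is
\[
\psi\longmapsto\int|\bar\partial\nabla^{1,0}\psi|^2\,\omega_\phi^n+\int|\partial\psi|^2_{\omega_\phi}\,h\,\omega^n ,
\]
and its kernel consists of the constants. So the set of solvable $t$ is open. It remains to estimate solutions with $\sup\phi=0$, uniformly in $t$.

The inequality $\mathbf G(\phi)\le\mathbf G(0)$ gives $\bK+t\bE\le C$. Since $t\le a<\lambda$, this bounds $\bE(\phi)$, and then \eqref{dom} bounds the entropy. Write $\omega_\phi^n=e^F\omega^n$, so that
\[
\Delta_\phi F=\tr_\phi\Ric(\omega)-t-he^{-F}.
\]
By Yau's theorem, solve $\omega_\psi^n=b^{-1}\sqrt{1+F^2}\,\omega_\phi^n$ with $\sup\psi=0$. The entropy bound gives $1\le b\le C$. Fix $L\ge1$ with $\pm\Ric(\omega)\le(L-1)\omega$. Fix $\delta\in(0,1/L)$ so small that $\int e^{-3L\delta\psi}\omega^n\le C$. Then $\omega_\phi^n\le\delta^n\omega_\psi^n+C\omega^n$.

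Let $w$ be the largest $(1-\delta)\omega$-psh function below $\phi-\delta\psi$. Its Monge--Amp\`ere measure is carried by the contact set. On that set,
\[
((1-\delta)\omega+dd^cw)^n\le\omega_\phi^n-\delta^n\omega_\psi^n\le C\omega^n .
\]
Hence $w$ has bounded oscillation \cite{Ko}, and the contact set has volume at least $1/C$. On the contact set $w\ge\phi$, and $\int|\phi|\,\omega^n\le C$. It follows that $\phi-\delta\psi\ge w\ge-C$.

By the arithmetic--geometric mean inequality,
\[
\Delta_\phi\big(F+L(\delta\psi-\phi)\big)\ge-C-Ce^{-F}+c\,(1+F^2)^{1/(2n)} .
\]
So $F\le C$ at a maximum point of $F+L(\delta\psi-\phi)$, and therefore $F\le C-L\delta\psi$ everywhere. The densities of $\omega_\phi^n$ and $\omega_\psi^n$ are then bounded in $L^2$. By \cite{Ko}, $\phi$ and $\psi$ are bounded, and so $F\le C$. At a minimum point of $F+L\phi$ we have $he^{-F}\le nL-t$. Hence also $F\ge-C$.

Thus $S(\omega_\phi)=t+he^{-F}$ is bounded. By Chen--Cheng \cite{CC1}, bounds on the entropy and the scalar curvature give bounds on $\|\phi\|_{W^{4,p}}$ and $\|F\|_{W^{2,p}}$ for all $p<\infty$. Elliptic regularity then bounds all derivatives. So \eqref{eq} is solvable at $t=a$, and the solution has $S>a$.
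\end{proof}

\end{document}
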